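\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\nA}{\mathbb{A}}
\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\bl}{Bl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Asymptotic Regularity and Degree]{Asymptotic Regularity and the Degree of a Projective Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
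Let $\sI$ be the ideal sheaf of a projective variety $X$ of degree $d$, and let $s=\lim \reg\sI^t/t$ be its $s$-invariant. This number depends only on the integral closure of $\sI$, and it is at most $d$ when $X$ has isolated singularities. We show that for arbitrary $X$ no primitive recursive function of $d$ bounds $s$. Hence the Eisenbud--Goto inequality cannot be saved by passing to large powers or by working up to integral closure. We then fix the dimension $r$ of $X$ and show that the exponent in the best polynomial bound for $s$ is $2^{\Theta(r)}$. Already for surfaces, $s$ can grow quadratically in $d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent This paper is concerned with how large the asymptotic Castelnuovo--Mumford regularity of a projective variety can be, compared with its degree. The ground field is $\nC$, and all varieties are integral.

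We begin with the reason to expect a good answer. For a homogeneous ideal $I$, Kodiyalam \cite{Kod} and Cutkosky, Herzog and Trung \cite{CHT} proved that $\reg I^t$ is eventually linear in $t$. For an ideal sheaf $\sI$ on $\nP^n$, Cutkosky, Ein and Lazarsfeld \cite{CEL} proved that
$$\lim_{t\to\infty}\frac{\reg\sI^t}{t}=s(\sI),$$
where $s(\sI)$ is the reciprocal of the Seshadri constant of $\sI$. Niu showed that $\reg\sI^t-ts(\sI)$ is bounded \cite{Niu1}, and that it is eventually constant when $s(\sI)$ equals the generating degree of $\sI$ \cite{Niu2}.

In many respects $s$ is far better behaved than the regularity itself. It never exceeds the generating degree, so the doubly exponential behavior of the Mayr--Meyer ideals \cite{MM,BM} disappears in the limit. It is also unchanged by integral closure. For instance, the ideal $(x^2,y^2,f(z,w)xy)$ on $\nP^3$ has $s=2$ whatever the degree of $f$ is \cite{CEL}.

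Now let $\sI$ define a variety $X$ of degree $d$. If $X$ is nonsingular, it is cut out by forms of degree $d$ \cite{Mum}, and so $s(\sI)\le d$. The Eisenbud--Goto conjecture \cite{EG} would give the same inequality for every $X$. McCullough and Peeva \cite{MP} disproved the conjecture by constructing prime ideals whose generating degrees are not bounded by any polynomial in $d$. As the example above shows, however, a generator of large degree need not affect $s$. One may therefore still hope that the Eisenbud--Goto inequality, or at least some reasonable bound, holds asymptotically. Our main theorem says that this is very far from true.

Define functions on the positive integers by
\begin{equation}\label{eq:A}
A_0(n)=n+1,\qquad A_{\ell+1}(n)=\underbrace{A_\ell\circ\cdots\circ A_\ell}_{n\text{ times}}\,(n).
\end{equation}
Thus $A_1(n)=2n$, $A_2(n)=2^nn$, and $A_3(n)$ is at least a tower of $n$ twos. The Ackermann function $\ell\mapsto A_\ell(\ell)$ eventually exceeds every primitive recursive function.

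\begin{theorem}\label{intr:main}
There is a constant $C$ such that for every $\ell\ge1$ there is a projective variety $X$, with ideal sheaf $\sI$, satisfying
$$\deg X\le C\ell\qquad\text{and}\qquad s(\sI)>A_\ell(\ell).$$
The codimension of $X$ does not depend on $\ell$.
\end{theorem}

\noindent Some bound for $s$ in terms of the degree alone does exist. Indeed, Caviglia, Chardin, McCullough, Peeva and Varbaro \cite{CCMPV} deduced one for the regularity from the work of Ananyan and Hochster \cite{AH}. Its known explicit form has Ackermann-type growth (see the discussion in \cite{CH}). By the theorem, growth of this type is unavoidable even for the slope of $\reg\sI^t$.

In terms of equations, the theorem has the following consequence.

\begin{corollary}\label{intr:cor}
Let $f$ be a primitive recursive function. There is a projective variety $X$, with ideal sheaf $\sI$ and homogeneous prime ideal $I$, such that:
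\begin{enumerate}
\item $\reg I^t\ge\reg\sI^t>f(\deg X)\,t$ for every $t\ge1$;
\item $\sI$ is not the integral closure of any ideal sheaf generated by forms of degree at most $f(\deg X)$.
\end{enumerate}
\end{corollary}

The varieties in Theorem \ref{intr:main} have very large dimension, so we next ask what happens when the dimension is fixed. Let $S(r,d)$ be the supremum of $s(\sI)$ over all projective varieties of dimension at most $r$ and degree at most $d$.

\begin{theorem}\label{intr:dim}
For every $r\ge3$ there is a constant $c_r>0$ such that for $d\gg0$,
$$c_r\,d^{\,2^{r/2}/(4r)}\ \le\ S(r,d)\ \le\ d^{\,2^r}.$$
\end{theorem}

\noindent The upper bound follows from a theorem of Hoa \cite{Hoa} on the regularity. Our contribution is the lower bound, which shows that the doubly exponential dependence on $r$ survives in the limit.

Finally, we locate the first dimension in which $s\le d$ fails. For the regularity itself, surfaces violating the Eisenbud--Goto inequality were found by Han and Kwak \cite{HK}.

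\begin{theorem}\label{intr:low}
If $X$ has only finitely many singular points, in particular if it is a curve, then $s(\sI)\le\deg X$. On the other hand, there are surfaces $X\subset\nP^5$ of arbitrarily large degree with $s(\sI)>(\deg X)^2/216$.
\end{theorem}

Let us describe the method and its sources. As in \cite{MP} and \cite{CCMPV}, we use a Rees-type construction to turn syzygies into equations of a variety. To bound $s$ from below we need an equation of large degree that is still needed in every power of the ideal. We obtain it from a syzygy whose large degree is carried by a single variable $b$, and which does not vanish along the $b$-axis. Such syzygies are encoded by the $e$-pairs of Definition \ref{def:pair}, and we give two operations on $e$-pairs. The first hides many equations as the coefficients of one equation. A device of this kind is used for projective dimension by McCullough \cite{McC}; our version can be applied recursively to its own auxiliary equations. The second operation squares $e$, and is a module-theoretic form of the idea of Mayr and Meyer \cite{MM}.

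Section 2 contains the lower bound for $s$ coming from an $e$-pair. The two operations are treated in Sections 3 and 4, where Theorems \ref{intr:main} and \ref{intr:dim} are proved. Section 5 proves Theorem \ref{intr:low}.

\section{A lower bound for asymptotic regularity}

\noindent In this section we attach a variety to a module with two marked elements, and estimate its degree and its $s$-invariant. For a nonzero ideal sheaf $\sI$ on $\nP^n$, let $\mu:\bl_{\sI}\nP^n\to\nP^n$ be the blowing-up, $E$ its exceptional divisor and $H$ a hyperplane. Put
$$s(\sI)=\min\{\,s\mid s\mu^*H-E\text{ is nef}\,\},$$
and let $d(\sI)$ be the least $k$ for which $\sI(k)$ is globally generated. We use the following facts from \cite[Theorem B, Proposition D and Lemma 1.4]{CEL}.

\begin{theorem}[Cutkosky--Ein--Lazarsfeld]\label{thm:CEL}
One has $ts(\sI)\le d(\sI^t)\le\reg\sI^t$ for all $t\ge1$, and
$$s(\sI)=\lim_{t\to\infty}\frac{d(\sI^t)}{t}=\lim_{t\to\infty}\frac{\reg\sI^t}{t}.$$
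Moreover $\sI$ and its integral closure have the same $s$-invariant.
\end{theorem}

Our polynomial rings carry a distinguished variable $b$. We write
$$R=\nC[b,x_1,\dots,x_N],\qquad \fn=(x_1,\dots,x_N),$$
so that $\fn$ is the ideal of the $b$-axis. Polynomials are not assumed to be homogeneous, and degree means total degree.

\begin{definition}\label{def:pair}
Let $M$ be an $R$-module and let $e\ge1$. A pair $(w,w')$ of elements of $M$ is an \emph{$e$-pair} if
$$w'=b^ew\qquad\text{and}\qquad \Ann_R(w)\subseteq\fn.$$
\end{definition}

Suppose that $g_0,\dots,g_m\in R^h$ are vectors such that the classes of $g_0$ and $g_1$ form an $e$-pair $(w,w')$ in
$$M=R^h/(Rg_2+\dots+Rg_m).$$
Write $g_i=(g_{i,0},\dots,g_{i,h-1})$ and put $G_i=\sum_j g_{i,j}z^j\in R[z]$. Consider the morphism
$$\Phi:\nA^{N+3}\longrightarrow\nA^{N+m+2},\qquad (b,x,z,\lambda)\longmapsto(b,x,\lambda G_0,\dots,\lambda G_m).$$
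Let $X\subset\nP^{N+m+2}$ be the projective closure of its image, and let $\sI$ be the ideal sheaf of $X$. Then $X$ is a variety of dimension at most $N+3$.

\begin{lemma}\label{lem:deg}
Let $\delta_i\ge0$ be integers with $\deg G_i\le\delta_i$, and let $\delta=\max\delta_i$. Then
$$\deg X\le\prod_{i=0}^m(\delta_i+1)\qquad\text{and}\qquad \deg X\le(\delta+1)^{N+3}.$$
\end{lemma}

\begin{proof}
By B\'ezout's inequality, the graph $\{y_i=\lambda G_i,\ 0\le i\le m\}$ has degree at most $\prod(\delta_i+1)$. The image of $\Phi$ is a linear projection of this graph, and a linear projection does not increase the degree. This gives the first bound.

For the second, take $\dim X$ general hyperplanes. They meet $X$ in $\deg X$ points, all lying in the image of $\Phi$. The preimage of these points has at least $\deg X$ irreducible components, and it is defined by $\dim X$ equations of degree at most $\delta+1$. B\'ezout's inequality again gives the bound.
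\end{proof}

These bounds do not involve $e$. The next result is the basis of all our examples in higher dimension.

\begin{proposition}\label{pro:lower}
With the notation above, $s(\sI)\ge e+1$.
\end{proposition}

\begin{proof}
The ideal of $X\cap\nA^{N+m+2}$ is the kernel $P$ of the $R$-algebra map
$$R[y_0,\dots,y_m]\longrightarrow R[z,\lambda],\qquad y_i\longmapsto\lambda G_i.$$
It is graded by the degree in the $y_i$. We have $P_0=0$, and comparing powers of $z$ gives
$$P_1=\Big\{\sum p_iy_i\ \Big|\ p_i\in R,\ \sum p_ig_i=0\text{ in }R^h\Big\}.$$
Let $\rho:R[y_0,\dots,y_m]\to\nC[b,y_0,y_1]$ set all the other variables equal to zero. Then $J=\rho(P)$ is a graded ideal with $J_0=0$. We claim that
\begin{equation}\label{eq:J1}
J_1=\nC[b]\cdot(y_1-b^ey_0).
\end{equation}
If $\sum p_ig_i=0$, then $(p_0+b^ep_1)w=0$ in $M$, so $p_0+b^ep_1\in\fn$. Hence
$$\rho\Big(\sum p_iy_i\Big)=\rho(p_1)(y_1-b^ey_0).$$
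Conversely, the equality $w'=b^ew$ gives a relation $\sum p_ig_i=0$ with $p_0=-b^e$ and $p_1=1$. This proves \eqref{eq:J1}.

It follows that $J^t=\rho(P^t)$ is zero in $y$-degrees below $t$, and that
$$(J^t)_t=\nC[b]\cdot(y_1-b^ey_0)^t.$$
Suppose that $\sI^t(k)$ is globally generated. Then $P^t$, and hence $J^t$, is generated by polynomials of total degree at most $k$. Since $(J^t)_t\neq0$, one of these generators of $J^t$ has a nonzero component of $y$-degree $t$. That component is a multiple of $(y_1-b^ey_0)^t$, so $k\ge t(e+1)$. Thus $d(\sI^t)\ge t(e+1)$ for all $t$, and Theorem \ref{thm:CEL} finishes the proof.
\end{proof}

\begin{remark}
The ideal $J$ defines a linear section of $X$ containing the $b$-axis. By \eqref{eq:J1}, the Zariski tangent space of this section at the point $(b,0,0)$ is the plane $y_1=b^ey_0$. So $s$ is large because a tangent plane turns $e$ times around a line.
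\end{remark}

\section{Reducing the number of equations}

\noindent By Lemma \ref{lem:deg} and Proposition \ref{pro:lower}, we should look for $e$-pairs with $e$ large that are defined by few equations of small degree. The number of variables is free. In this section the module $M$ is always cyclic.

\begin{definition}
An \emph{$e$-system} consists of a ring $R$ as in Section 2, a finite list of polynomials generating an ideal $I\subset R$, and two variables $w,w'$ among the $x_i$ whose classes form an $e$-pair in $R/I$. The polynomials in the list are called its \emph{equations}. The zero polynomial is allowed as an equation of any degree.
\end{definition}

\begin{example}\label{ex:chain}
Take the $e$ equations $x_{i+1}-bx_i$, $1\le i\le e$, in $\nC[b,x_1,\dots,x_{e+1}]$, with $w=x_1$ and $w'=x_{e+1}$. Here $R/I\cong\nC[b,x_1]$, so the class of $w$ has annihilator $I\subseteq\fn$. This is an $e$-system with $e$ equations of degree two.
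\end{example}

The following lemma trades $q^3$ equations for about $3q^2$.

\begin{lemma}\label{lem:compress}
Suppose that $q^3$ of the equations of an $e$-system have degree at most $D$. Then, after adjoining variables and changing $w,w'$, we obtain an $e$-system in which these $q^3$ equations are replaced by
\begin{enumerate}
\item $3q^2+2$ equations of degree at most $4$, and
\item one equation of degree at most $D+3$,
\end{enumerate}
while the remaining equations are unchanged.
\end{lemma}

\begin{proof}
Index the chosen equations as $f_{ijk}$ with $1\le i,j,k\le q$. Form $\tilde R$ by adjoining to $R$ the variables
$$u_{\nu i},\ v_{\nu i},\ c_\nu\quad(1\le\nu\le3,\ 1\le i\le q),\qquad \tilde w,\ \tilde w'.$$
Let $\tilde\fn\subset\tilde R$ be generated by all variables other than $b$, and put $\sigma=c_1c_2c_3$. The new equations are
\begin{align}
&u_{\nu i}v_{\nu i}-c_\nu,\qquad u_{\nu i}v_{\nu j}\quad(i\ne j),\label{eq:sel}\\
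&\tilde w-\sigma w,\qquad \tilde w'-\sigma w',\label{eq:name}\\
&F=\sum_{i,j,k}u_{1i}u_{2j}u_{3k}\,f_{ijk}.\label{eq:F}
\end{align}
Their number and degrees are as stated. Let $\tilde I\subset\tilde R$ be generated by them and by the equations that were not chosen. We check that $(\tilde w,\tilde w')$ is an $e$-pair in $\tilde R/\tilde I$.

Modulo the equations \eqref{eq:sel} we have
$$v_{1i}v_{2j}v_{3k}F\equiv\sigma f_{ijk}.$$
Hence $\sigma I\subseteq\tilde I$. Since $w'-b^ew\in I$, the equations \eqref{eq:name} give $\tilde w'-b^e\tilde w\in\tilde I$.

It remains to control the annihilator. For each $\nu$, let $\Lambda_\nu$ be the quotient of the polynomial ring in $u_{\nu i},v_{\nu i},c_\nu$ by the corresponding $q^2$ equations \eqref{eq:sel}. Grade it by giving $u_{\nu i}$ and $v_{\nu i}$ weight one and $c_\nu$ weight two. The relations of weight two are the $\nC$-linear combinations of these $q^2$ equations, and every nontrivial combination involves a monomial $u_{\nu i}v_{\nu j}$. So $c_\nu\ne0$ in $\Lambda_\nu$. Therefore $\sigma$ is a nonzero element of weight six in
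$$\Lambda=\Lambda_1\otimes_{\nC}\Lambda_2\otimes_{\nC}\Lambda_3.$$
Define a ring homomorphism
$$\varphi:\tilde R\longrightarrow(R/I)\otimes_{\nC}\Lambda$$
by $\varphi(\tilde w)=w\otimes\sigma$ and $\varphi(\tilde w')=w'\otimes\sigma$, sending every other variable to its class. It kills \eqref{eq:sel}, \eqref{eq:name} and $I$. Hence it also kills $F$, and so $\varphi(\tilde I)=0$.

Suppose that $p\tilde w\in\tilde I$, and let $p_0\in R$ be obtained from $p$ by setting all the new variables equal to zero. Then $\varphi(p)$ is the sum of $p_0\otimes1$ and terms of positive weight. The component of weight six of $\varphi(p\tilde w)=0$ is therefore $p_0w\otimes\sigma$. Since $\sigma\neq0$, we get $p_0w\in I$. Thus $p_0\in\fn$, and $p\in\tilde\fn$.
\end{proof}

The auxiliary equations \eqref{eq:sel} and \eqref{eq:name} have degree at most $4$ whatever $D$ is, so they can in turn be hidden by a later application of the lemma. To organize the recursion, say that an $e$-system has \emph{type}
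$$(n;\ell_1,\dots,\ell_k)$$
if its equations consist of $n$ polynomials of degree at most $4$ and $k$ further polynomials of degrees at most $3\ell_1+4,\dots,3\ell_k+4$. Recall the functions $A_\ell$ from \eqref{eq:A}. By induction they are increasing and satisfy $A_\ell(n)>n$.

\begin{proposition}\label{pro:rec}
Let $\ell\ge0$ and $n\ge194$, and let $L$ be a finite, possibly empty, sequence of nonnegative integers. If there is an $e$-system of type $(A_\ell(n);L)$, then there is an $e$-system of type $(n;\ell,L)$.
\end{proposition}

\begin{proof}
We use induction on $\ell$, for all $n$ and $L$ at once. For $\ell=0$, the types $(n+1;L)$ and $(n;0,L)$ have the same meaning.

Assume the statement for $\ell$, and take an $e$-system of type $(A_{\ell+1}(n);L)$. Put $n_0=n$ and $n_{i+1}=A_\ell(n_i)$. Then every $n_i\ge194$, and $n_n=A_{\ell+1}(n)$. Applying the induction hypothesis $n$ times, we obtain $e$-systems of types
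$$(n_{n-1};\ell,L),\quad(n_{n-2};\ell,\ell,L),\quad\dots,\quad(n;\underbrace{\ell,\dots,\ell}_{n},L).$$
Apart from the equations recorded by $L$, the last system has $2n$ equations, all of degree at most $3\ell+4$.

Let $q$ be the largest integer with $3q^2+2\le n$. Since $n\ge194$, we have $q\ge8$, and hence
$$2n\le6(q+1)^2+2\le q^3.$$
Add zero equations to these $2n$ equations until there are $q^3$, and apply Lemma \ref{lem:compress}. They are replaced by at most $n$ equations of degree at most $4$ and one equation of degree at most $3(\ell+1)+4$. After adding zero equations again, we have an $e$-system of type $(n;\ell+1,L)$.
\end{proof}

We can now prove the main theorem, in a slightly more precise form.

\begin{theorem}\label{thm:main}
For every $\ell\ge0$ there is a projective variety $X$ of codimension $196$, with ideal sheaf $\sI$, such that
$$\deg X\le4\cdot5^{194}\,(3\ell+5)\qquad\text{and}\qquad s(\sI)>A_\ell(194).$$
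\end{theorem}

\begin{proof}
Let $e=A_\ell(194)$. Apply Proposition \ref{pro:rec}, with $L$ empty, to Example \ref{ex:chain}. This gives an $e$-system of type $(194;\ell)$. Use the construction of Section 2 with $h=1$, $g_0=w$ and $g_1=w'$, and with the $195$ equations as $g_2,\dots,g_{196}$.

Here $\Phi$ does not depend on $z$, and $\lambda=y_0/w$ is a rational function on its image. So $X$ has dimension $N+2$ in $\nP^{N+198}$. The first bound in Lemma \ref{lem:deg} gives $\deg X\le2\cdot2\cdot5^{194}(3\ell+5)$, and Proposition \ref{pro:lower} gives $s(\sI)>e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intr:main}]
For $n\ge2$ we have $A_{\ell+1}(n)\ge A_\ell(A_\ell(n))>A_\ell(n)$. Hence $A_\ell(n)>\ell$, and then $A_{\ell+1}(n)\ge A_\ell(\ell)$. Apply Theorem \ref{thm:main} with $\ell+1$ in place of $\ell$, and take $C=44\cdot5^{194}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intr:cor}]
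The function $\ell\mapsto\max_{d\le C\ell}f(d)$ is primitive recursive, so it is smaller than $A_\ell(\ell)$ for large $\ell$. For such $\ell$, the variety of Theorem \ref{intr:main} has $s(\sI)>f(\deg X)$. The regularity of a graded ideal is at least that of its sheaf, so (1) follows from Theorem \ref{thm:CEL}. If $\sI$ is the integral closure of $\sJ$, the same theorem gives $d(\sJ)\ge s(\sJ)=s(\sI)$, which proves (2).
\end{proof}

\begin{remark}
(1) We have not tried to make $C$ small.

(2) The constructions in Sections 2--4 are defined over the integers. They give the inequality $d(\sI^t)\ge t(e+1)$ over any algebraically closed field.
\end{remark}

\section{Varieties of fixed dimension}

\noindent We now economize on variables rather than on equations. The second bound in Lemma \ref{lem:deg} does not depend on the number of relations of $M$, and the dimension of $X$ is bounded independently of the number of its generators. So we may use modules with large presentations. The next lemma squares $e$ at the cost of two variables, the same rate as in Yap's refinement \cite{Yap} of the Mayr--Meyer construction.

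\begin{lemma}\label{lem:square}
Let $a\ge1$. Suppose that an $R$-module $M$ has a finite presentation with $h$ generators and with entries of degree at most $a$, and that two of the generators form an $e$-pair. Let $\tilde R=R[p,q]$ and $\tilde\fn=(\fn,p,q)$. Then there is an $\tilde R$-module $\tilde M$ which has a finite presentation with $3h$ generators and with entries of degree at most $a$, such that two of the generators form an $e^2$-pair.
\end{lemma}

\begin{proof}
Let $(w,w')$ be the given pair. For $\xi\in\{b,p,q\}$, consider the homomorphism $R\to\tilde R$ that fixes each $x_i$ and sends $b$ to $\xi$. Let $M_\xi$ be the base change of $M$ along it, and let $w_\xi,w'_\xi\in M_\xi$ be the images of $w,w'$. The homomorphism is flat, since $\tilde R$ is a polynomial ring over its image. Therefore
\begin{equation}\label{eq:copies}
w'_\xi=\xi^ew_\xi\qquad\text{and}\qquad\Ann_{\tilde R}(w_\xi)\subseteq\fn\tilde R.
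\end{equation}
Let $\tilde M$ be the quotient of $M_b\oplus M_p\oplus M_q$ by the three relations
\begin{equation}\label{eq:glue}
w_b=w_p,\qquad w_b=w_q,\qquad p\,w_b=q\,w'_b.
\end{equation}
It has a presentation of the required kind. We show that $(w'_q,w'_p)$ is an $e^2$-pair in $\tilde M$.

Let $v$ be the common class of the $w_\xi$. By \eqref{eq:copies} and \eqref{eq:glue} we have $pv=qb^ev$. Hence
$$w'_p=p^ev=q^eb^{e^2}v=b^{e^2}w'_q.$$

For the annihilator, put
$$T=\tilde R/(\fn,\ p-qb^e)\cong\nC[b,q],$$
and embed $T$ in an injective $\tilde R$-module $Q$. By \eqref{eq:copies}, the assignment $w_\xi\mapsto1$ defines a homomorphism $\tilde Rw_\xi\to T$. Extend it to a homomorphism $M_\xi\to Q$, which necessarily sends $w'_\xi$ to $\xi^e$. The sum of these three maps respects the relations \eqref{eq:glue}, because $p=qb^e$ in $T$. We obtain a homomorphism $\tilde M\to Q$ sending $w'_q$ to $q^e\in T$. As $T$ is a domain and $q^e\neq0$ in $T$, we conclude that
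$$\Ann_{\tilde R}(w'_q)\subseteq(\fn,\ p-qb^e)\subseteq\tilde\fn,$$
as required.
\end{proof}

\begin{proposition}\label{pro:dim}
For all integers $k\ge0$ and $a\ge1$ there is a projective variety $X$, with ideal sheaf $\sI$, such that
$$\dim X\le2k+3,\qquad\deg X\le(a+2\cdot3^k)^{2k+3},\qquad s(\sI)>a^{2^k}.$$
\end{proposition}

\begin{proof}
Over $\nC[b]$, take the module with generators $w,w'$ and the single relation $w'=b^aw$. It is free on $w$, so $(w,w')$ is an $a$-pair. Apply Lemma \ref{lem:square} $k$ times. We get an $a^{2^k}$-pair with $N=2k$, in a module with $h=2\cdot3^k$ generators and with relations whose entries have degree at most $a$.

In the construction of Section 2, take the two marked generators as $g_0,g_1$ and the relations as $g_2,\dots,g_m$. Then $\deg G_i\le a+h-1$ for every $i$. The result follows from the second bound in Lemma \ref{lem:deg} and from Proposition \ref{pro:lower}.
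\end{proof}

\begin{proof}[Proof of Theorem \ref{intr:dim}]
Put $k=\lfloor(r-3)/2\rfloor$, so that $2k+3\le r$ and $k\ge r/2-2$. For $d\gg0$, the integer
$$a=\lfloor d^{1/(2k+3)}\rfloor-2\cdot3^k$$
is at least $\frac12d^{1/(2k+3)}$. Proposition \ref{pro:dim} gives
$$S(r,d)\ \ge\ 2^{-2^k}d^{\,2^k/(2k+3)}\ \ge\ 2^{-2^k}d^{\,2^{r/2}/(4r)}.$$

For the upper bound we use Hoa's theorem on reduced graded rings \cite{Hoa}. For the homogeneous ideal $I$ of a variety of dimension $r\ge1$ and degree $d$, it states that
$$\reg I\le\Big(\frac{d(d-1)}2+d\Big)^{2^{r-1}}.$$
The right-hand side is at most $d^{\,2^r}$, and $s(\sI)\le\reg\sI\le\reg I$.
\end{proof}

\section{Curves and surfaces}

\noindent In this last section we prove Theorem \ref{intr:low}. Its first half is an easy consequence of Mumford's construction of equations by cones, and we include it for comparison.

\begin{proposition}\label{pro:isolated}
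If $X\subset\nP^n$ has degree $d$ and finitely many singular points, then $s(\sI)\le d$.
\end{proposition}

\begin{proof}
The hypersurface cones over $X$ have degree at most $d$. They cut out $X$ as a set, and they cut it out as a scheme at its nonsingular points \cite[Theorem 1]{Mum}. So the base locus of $|d\mu^*H-E|$ lies over a finite subset of $\nP^n$. An irreducible curve not contained in this base locus has nonnegative intersection with $d\mu^*H-E$. A curve contained in it is contracted by $\mu$, and has positive intersection because $-E$ is $\mu$-ample. Thus $d\mu^*H-E$ is nef.
\end{proof}

For surfaces we argue as in Proposition \ref{pro:lower}, by looking at the equations of lowest order along a singular curve. Their degree is now controlled by the nef cone of an abelian surface, a tool also used in the examples of \cite{CEL}.

Let $B\subset\nP^2$ be a nonsingular cubic with a group structure. Let $p\ge2$ be an integer not divisible by $3$, and let $q=p+1$. Since $p$ and $q$ are coprime,
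$$\Gamma=\{(p\alpha,q\alpha)\mid\alpha\in B\}\subset B\times B\subset\nP^2\times\nP^2$$
is a nonsingular elliptic curve. Let $P\subset\nC[x_0,x_1,x_2,y_0,y_1,y_2]$ be its bihomogeneous prime ideal. With the total grading, $P$ defines a surface $X\subset\nP^5$. It is the union of the lines joining $p\alpha$ to $q\alpha$ on two copies of $B$ lying in disjoint planes.

\begin{proposition}\label{pro:surface}
The surface $X$ has degree $3(p^2+q^2)$, and its ideal sheaf satisfies
$$s(\sI)\ \ge\ \frac{(p^2+2)(q^2+2)}{6}\ >\ \frac{(\deg X)^2}{216}.$$
\end{proposition}

\begin{proof}
Let $F_1,F_2$ be the numerical classes of the fibers of the two projections of $B\times B$. Then
$$F_1^2=F_2^2=\Gamma^2=0,\qquad F_1\cdot F_2=1,\qquad\Gamma\cdot F_1=p^2,\qquad\Gamma\cdot F_2=q^2,$$
and $\sO(a,c)$ has class $3aF_1+3cF_2$. The surface $X$ is the birational image of $\nP(\sO_\Gamma(1,0)\oplus\sO_\Gamma(0,1))$ under a base point free system of sections of the tautological bundle. So $\deg X=3p^2+3q^2$.

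Let $T$ be the bihomogeneous coordinate ring of $B\times B$. It is a domain, with $T_{a,c}=H^0(B\times B,\sO(a,c))$ for $a,c\ge0$. The $(a,c)$-component of the ideal $PT$ is $H^0(\sO(a,c)(-\Gamma))$, and this line bundle has degree $3c-p^2$ on $F_1$. Put $j=(p^2+2)/3$, which is an integer. The component vanishes if $c<j$, and it is nonzero if $c=j$ and $a\gg0$. Fix a nonzero $f\in PT$ of bidegree $(a,j)$.

Suppose that $\sI^t(k)$ is globally generated. Its global sections form the degree $k$ part of the saturation of $P^t$. This saturation is bigraded, so the sections have a bihomogeneous basis $h_1,h_2,\dots$. For large $\nu$, the element $x_0^\nu f^t\neq0$ lies in the ideal of $T$ generated by the $h_i$. Hence some $h=h_i$ is nonzero in $T$ and has $y$-degree at most $jt$.

On the other hand, $x_0^\nu h\in P^t$ for large $\nu$. This forces the $y$-degree of $h$ to be at least $jt$. It also shows that $h$ vanishes to order at least $t$ along $\Gamma$, since $x_0$ does not vanish identically on $\Gamma$. So $h$ gives a nonzero section of $\sO(k-jt,jt)(-t\Gamma)$.

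Effective divisors on an abelian surface are nef. With $\tau=k/t-j$ we therefore get
$$0\le(3\tau F_1+3jF_2-\Gamma)^2=18\tau j-6\tau p^2-6jq^2=6(2\tau-jq^2).$$
Thus $k/t\ge j(q^2+2)/2$, and Theorem \ref{thm:CEL} gives the first inequality. The second follows from $(p^2+2)(q^2+2)\ge(pq+2)^2$ and $\deg X=6pq+3$.
\end{proof}

Propositions \ref{pro:isolated} and \ref{pro:surface} prove Theorem \ref{intr:low}.

\begin{example}
For $p=7$ we obtain a surface of degree $339$ in $\nP^5$ with $\reg\sI^t\ge561\,t$ for all $t\ge1$.
\end{example}

\begin{remark}
Two questions are not settled here. First, we determine the growth of $S(r,d)$ only up to the gap in Theorem \ref{intr:dim}; for surfaces our bounds place the exponent of $d$ between $2$ and $4$. Second, our constructions give no control over normality. We do not know whether Theorem \ref{intr:main} remains true for normal varieties.
\end{remark}

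\end{document}
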